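\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thrm}[lem]{Theorem}
\newtheorem{dfn}[lem]{Definition}
\newtheorem{tm}{Theorem}
\newtheorem{crrr}{Corollary}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\FT}{\mathrm{FT}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cut}{cut}

\title{Khovanov homology of doubled knots and the slice genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over any field, we extract a concordance homomorphism $\theta$ from the Khovanov complex of the two-strand cable of a knot. We prove that $|\theta(K)|\le 3g_*(K)$, with $4$ in place of $3$ in characteristic two. This bound can be arbitrarily large when all Rasmussen invariants vanish. As an application, we show that the Rasmussen invariants of all characteristics are linearly independent, even on topologically slice knots.
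\end{abstract}

\maketitle

\section{Introduction}

In \cite{Ras}, Rasmussen used Khovanov homology to define a concordance homomorphism $s$, and proved that $|s(K)|\le 2g_*(K)$, where $g_*$ is the smooth slice genus. There is such an invariant $s_c$ for each characteristic $c=0,2,3,5,\dots$ \cite{MTV}, \cite{LS}. The inequality has since been carried over to $\mathfrak{sl}_N$ homology \cite{Lobb}, \cite{Wu}, refined by means of Steenrod squares and integer coefficients \cite{LS}, \cite{Sch}, \cite{Lew}, and extended to other four-manifolds \cite{MMSW}, \cite{Ren}, \cite{RW}. Further obstructions to sliceness were recently found in \cite{Sano} and \cite{Grlj}. Here we define an integer $\theta_c(K)$ from the Khovanov complex of two parallel copies of $K$.

Our main result adds a second term to Rasmussen's inequality.

\begin{tm}\label{T1}
If $c\neq 2$, then for every knot $K$
\[
\max\Big\{\frac{|s_c(K)|}{2},\ \frac{|\theta_c(K)|}{3}\Big\}\le g_*(K).
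\]
For $c=2$, the same holds with $4$ in place of $3$.
\end{tm}

\noindent The new constants are optimal at least for $c=0,2,3$. Moreover, $\theta_0$ is unbounded on a family of knots for which every $s_c$, and indeed every slice-torus invariant, is zero.

The invariant $\theta_c$ is additive, and it controls the Rasmussen invariants of the $t$-twisted positive Whitehead doubles $W(K,t)$:

\begin{tm}\label{T2}
For every $c$, the invariant $\theta_c$ is a homomorphism from the concordance group to $\Z$. We have $s_c(W(K,t))=2$ for $t<\theta_c(K)$, and $s_c(W(K,t))=0$ for $t>\theta_c(K)$.
\end{tm}

\noindent On torus knots, it detects the characteristic:

\begin{tm}\label{T3}
For each $n\ge2$ there is a constant $C_n$ such that, for all $k\ge0$,
\begin{align*}
\theta_c(T_{n,kn+1})&\ge kn^2-C_n &&\text{if $c$ is a prime dividing $n$,}\\
\theta_c(T_{n,kn+1})&\le k(n^2-1)+C_n &&\text{for all other $c$.}
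\end{align*}
\end{tm}

\noindent It follows that none of the inequalities $|s_c|\le 2g_*$ with $c$ prime is implied by the others.

\begin{tm}\label{T4}
For every prime $p$ there is an untwisted Whitehead double $K_p$ with $s_p(K_p)=2$ and $s_c(K_p)=0$ for all $c\ne p$.
\end{tm}

\noindent Thus the sum of $N$ copies of $K_p$ has slice genus $N$, while its Rasmussen invariants vanish in every characteristic but one.

\begin{crrr}\label{C1}
The homomorphisms $s_0,s_2,s_3,s_5,\dots$ are linearly independent. A sequence of even integers $(a_0,a_2,a_3,a_5,\dots)$ is of the form $(s_c(K))_c$ if and only if $a_p=a_0$ for all but finitely many $p$. In this case $K$ can be chosen topologically slice.
\end{crrr}

The jump in the function $t\mapsto s(W(K,t))$ was first studied by Livingston and Naik \cite{LN} and by Hedden and Ording \cite{HO}. The work closest to ours is that of Lewark and Zibrowius \cite{LZ}, who write $\vartheta_c(K)$ for the least $t$ with $s_c(W(K,t))=0$. Using immersed curves, they show that the doubled tangle of $K$ is approximated by a twist, and deduce that $\vartheta_2$ is a homomorphism. For $c\ne2$ their satellite formula, from which additivity would follow, is left as a conjecture. Our definition of $\theta_c$ is an algebraic version of their approximation. By Theorem~\ref{T2},
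\[
\theta_c\le\vartheta_c\le\theta_c+1,
\]
and hence $\theta_2=\vartheta_2$. We do not decide whether $\theta_c=\vartheta_c$ in general. Bounds on $\vartheta$ are known in terms of Thurston--Bennequin numbers \cite{LN} and the unknotting number \cite{KL}, but we know of no earlier bound in terms of the slice genus.

The question of how $s_c$ depends on $c$ goes back to \cite{LS}, which records Seed's example with $s_2\ne s_0$. A few more small primes have been separated by computer \cite{LZ}, \cite{Sch}. The idea of looking for examples among Whitehead doubles of torus knots is due to Lewark and Zibrowius. Our knots $K_p$ involve one large parameter, which we have not made explicit.

Here is the plan of the paper. Section 2 recalls the Khovanov complex of a tangle. In section 3 we define $\theta_c$ and prove Theorem~\ref{T2}. Section 4 describes $\theta_c$, up to a bounded error, in terms of modules over $\F[x_1,\dots,x_r]/(x_i^2)$. We use this description to prove Theorem~\ref{T1} in section 5, and Theorems~\ref{T3} and~\ref{T4} in section 6. Four lemmas about twists are stated where they are needed and proved in section 7.

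Throughout, $\F$ is the prime field of characteristic $c$, and we often drop the subscript $c$. All complexes are bounded, and all morphisms are homogeneous. We write $U$ for the unknot and $-K$ for the concordance inverse of $K$.

\section{Review of the tangle complex}

\subsection{Cobordism categories}
Bar-Natan \cite{BN} assigns to an oriented tangle diagram a complex whose terms are crossingless tangles and whose differentials are cobordisms. We use the same letter for a diagram and its complex. The construction respects planar gluing, and Reidemeister moves give homotopy equivalences. Closed circles in the terms can be removed at the cost of taking direct sums. Link cobordisms induce maps which are isotopy invariant up to sign \cite{Jac}, \cite{BN}. If $X$ and $Y$ are tangles with the same boundary, the complex of morphisms from $X$ to $Y$ is, up to a fixed shift in $q$-grading, the complex of the link $\overline X\cup Y$. Here $\overline X$ is the reflection of $X$.

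We need two versions of the theory. The \emph{universal} version uses undotted cobordisms modulo Bar-Natan's local relations. In it, morphism spaces compute reduced Bar-Natan homology over $\F[H]$. For a knot $J$, this homology modulo torsion is free of rank one, and its generator has $q$-grading $s(J)$; see \cite{KWZ}.

The \emph{ordinary} version is a specialization of the universal one. It uses dotted cobordisms, assigns $A=\F[x]/(x^2)$ to a circle, and computes the unreduced Khovanov homology $Kh$. In this version, moving a dot past a crossing changes its sign, up to homotopy.

\subsection{Tangles with four endpoints}
Let $I$ be the tangle with two vertical strands, and let $e$ be a cup above a cap. Stacking is denoted by $\otimes$. We write $\sS$ for either saddle between $I$ and $e$. On either object, let $\sD$ be the identity cobordism with a handle on one sheet, minus $\sS^2$. By \cite[Theorem 1.1]{KWZ}, the universal category with four endpoints is equivalent to the graded additive category $\B$ generated by these objects and morphisms, subject only to
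\[
\sS\sD=\sD\sS=0.
\]
Let $\tau$ be the right-handed full twist on two oppositely oriented strands. Then
\begin{equation}\label{Eq:tau}
\tau\simeq\big(I\xrightarrow{\sS}e\xrightarrow{\sD}\underline{e}\big),\qquad
\tau^{-1}\simeq\big(\underline{e}\xrightarrow{\sD}e\xrightarrow{\sS}I\big),
\end{equation}
where the underlined terms have homological degree $0$. The saddle on the last term of $\tau$ defines a chain map $\phi\colon\tau\to I$.

\subsection{Doubles}
Let $L(K,f)$ be the oriented boundary of an annulus with core $K$ and framing $f$. Opening the annulus at one place gives a tangle $C(K,f)$ with four endpoints. We have $C(U,f)\simeq\tau^f$ and
\begin{equation}\label{Eq:sum}
C(K,f)\otimes C(K',f')\simeq C(K\#K',f+f').
\end{equation}
Closing $C(K,f)$ with $I$ gives $L(K,f)$, closing it with $e$ gives the unknot, and closing it with a positive clasp gives $W(K,f)$. For example, $W(U,-1)$ is the right-handed trefoil. The following result holds for every integer-valued slice-torus invariant, and we state it for $s_c/2$.

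\begin{thrm}[\cite{LN}]\label{Thm:LN}
The function $t\mapsto s(W(K,t))$ takes only the values $0$ and $2$. It is $0$ for large $t$, and it is $2$ when $t$ is at most the maximal Thurston--Bennequin number $TB(K)$.
\end{thrm}

\section{Definition and First Properties of $\theta$}

In this section we use the universal theory.

\subsection{Local maps}
The endomorphism $\sD$ of $I$ vanishes when stacked with a cup or a cap. Its positive powers therefore span an ideal for both composition and $\otimes$. Let $\B'$ be the quotient of $\B$ by this ideal, and put
\[
O=\End(e)=\F[a,b]/(ab),\qquad a=\sS^2,\quad b=\sD.
\]
The functor $\Hom(e,-)$ sends $e$ to $O$ and $I$ to $O/b$. Comparing morphism spaces, we see that it identifies $\B'$ with the category of finite sums of shifts of these two $O$-modules.

\begin{lem}
Let $M$ be the complex of $O$-modules corresponding to $C(K,f)$. Then $H^*(M)\cong O/b$, in homological degree $0$.
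\end{lem}

\begin{proof}
The complex $M$ computes the reduced homology $\F[H]$ of the unknot, and $H=\pm(a+b)$. Since $a$ and $b$ act homogeneously and $ab=0$, the homology is $O/a$ or $O/b$. At $q=1$ the Euler characteristic of a tangle is unaffected by crossing changes, so that of $C(K,f)$ is the class of $I$. Hence $M[a^{-1}]$ is not acyclic, which excludes $O/a$.
\end{proof}

A chain map over $\B$ or $\B'$ between complexes of the form $C(K,f)$ is called \emph{local} if it induces an isomorphism on these homology groups. For example, $\phi$ is local. Equivalently, a map is local if it becomes a homotopy equivalence when the two lower endpoints are joined by a cup. Joining these endpoints turns any $C(K,f)$ into a trivial arc, so a tensor product of local maps is local.

\begin{prop}\label{Prop:dich}
For $C=C(K,f)$, exactly one of the following holds over $\B'$.
\begin{enumerate}
\item There is a local map $C\to I$.
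\item There is a local map $\tau^{-1}\to C$.
\end{enumerate}
The second holds if and only if there is $y\in M^0$ such that $dy\in bM$ and $ay$ generates $H^0(M)$.
\end{prop}

\begin{proof}
The quotient $M/bM$ is a complex of free graded $\F[a]$-modules, and it agrees with $M$ after inverting $a$. Thus $N=H^0(M/bM)/\text{torsion}$ is free of rank one. Projection and multiplication by $a$ give maps
\[
H^0(M)\longrightarrow N\longrightarrow H^0(M)
\]
whose composite is multiplication by $a$ on $\F[a]$. Exactly one of the two is an isomorphism.

A chain map $M\to O/b$ factors through $M/bM$, and every homomorphism $N\to\F[a]$ is induced by such a map. So the first arrow is an isomorphism exactly when (1) holds. The second is an isomorphism exactly when an element $y$ as in the statement exists. Finally, $\tau^{-1}$ is the complex $O\xrightarrow{b}O\to O/b$, whose homology is generated by $a$ in the first term. A chain map from it to $M$ is a triple $(y,y',dy')$ with $dy=by'$, and it is local when $ay$ generates $H^0(M)$.
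\end{proof}

\begin{lem}\label{Lem:Wh}
If $C(K,f)$ satisfies {\rm(2)}, then $s(W(K,f))=2$. If $s(W(K,f))=2$, there is a local map $I\to C(K,f)$ over $\B$.
\end{lem}

\begin{proof}
The reflection of the positive clasp has complex $Z=(e\xrightarrow{\sS}I\xrightarrow{\sD}\underline I)$. Precomposition with the saddle from $e$ to the last term of $Z$ gives an $\F[H]$-linear map $\pi$ from the homology of $W(K,f)$ to $H^*(M)$.

Suppose $y\in M^0$ and $dy\in bM$. Because $\sD\sS=0$, the morphism $y\sS\colon I\to C(K,f)$ is a chain map over $\B$. Because $\sS\sD=0$, it extends by zero over $Z$. The image of this extension under $\pi$ is $ay$. Taking $y$ to be a generating cycle shows that $\pi\ne0$. We also see that $\pi$ is onto in case (2).

The $q$-degree of $\pi$ does not depend on $(K,f)$. The complex $C(U,-1)\simeq\tau^{-1}$ satisfies (2) and the trefoil has $s=2$, so this degree is $-2$. It follows that, in general, $\pi$ is onto if and only if $s(W(K,f))=2$. When $\pi$ is onto, a preimage of the generator restricts to a local map on the subcomplex $\underline I$ of $Z$.
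\end{proof}

\subsection{The invariant}
Consider the set of $f$ for which $C(K,f)$ satisfies (1). Tensoring with $\phi$ shows that it is closed under increasing $f$. It contains all large $f$, by Lemma~\ref{Lem:Wh} and Theorem~\ref{Thm:LN}. On the other hand, a local map $I\to C(K,f)$ gives a local map $\tau^{-1}\to C(K,f-1)$, so that $f-1$ is not in the set. The same two results now show that the set is bounded below.

\begin{dfn}
$\theta(K)$ is the least $f$ for which there is a local map $C(K,f)\to I$ over $\B'$.
\end{dfn}

\noindent By Proposition~\ref{Prop:dich}, a local map $I\to C(K,f)$ exists over $\B'$ if and only if $f\le\theta(K)$. Thus $\theta(K)$ is the unique framing for which there are local maps in both directions.

\begin{proof}[Proof of Theorem~\ref{T2}]
Tensoring local maps and using \eqref{Eq:sum}, we find that $\theta(K\#K')=\theta(K)+\theta(K')$. By Lemma~\ref{Lem:Wh}, $t<\theta(K)$ implies $s(W(K,t))=2$, which in turn implies $t\le\theta(K)$. This proves the statement about doubles.

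If $K$ is slice, then $W(K,t)$ is concordant to $W(U,t)$, so $|\theta(K)|\le1$. The same is true for all multiples of $K$, and hence $\theta(K)=0$. Therefore $\theta$ descends to the concordance group.
\end{proof}

\section{Bands and Modules}

From now on we use the ordinary theory. The \emph{internal degree} is $-1/2$ times the $q$-degree, so that a dot has internal degree $1$. We write $\Hom^n$ for homotopy classes of morphisms of homological degree $n$ and any internal degree. The \emph{weight} of a morphism is the sum of its homological and internal degrees.

\subsection{The twist}
Shift $\tau$ so that $\phi$ has internal degree $0$. For $j\ge1$, we have the standard model
\begin{equation}\label{Eq:tauj}
\tau^j\simeq\big(I\xrightarrow{\sS}e\xrightarrow{x-x'}e\xrightarrow{x+x'}\cdots\xrightarrow{x-x'}\underline e\big).
\end{equation}
There are $2j$ copies of $e$, and $x,x'$ are the dots on its two arcs. The complex of morphisms from $\tau^j$ to $I$ has the form $A\to\cdots\to A\to A\otimes A$, and its $n$-th term is generated by one element of internal degree $-n$. This proves

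\begin{lem}\label{Lem:wt}
$\Hom^n(\tau^j,I)$ vanishes in negative weights, and has dimension at most one in weight zero.
\end{lem}

Besides $\phi$, we need two other morphisms of weight zero. The first is the projection $\psi\in\Hom^2(\tau,I)$ onto the term $I$. The second exists only for $c=2$: it is the morphism $\chi\in\Hom^1(\tau^2,I)$ given by the saddle on the term of degree $-1$.

The cone of $\psi$ is built from two copies of $e$. The cone $Q$ of $\phi$ becomes contractible when it is capped off on either side. Indeed, capping it gives the exact sequence of $A$-bimodules
\begin{equation}\label{Eq:ext}
0\to A\xrightarrow{\Delta}A\otimes A\xrightarrow{x-x'}A\otimes A\xrightarrow{m}A\to0,
\end{equation}
which splits as a sequence of left or right modules. The maps $\phi,\psi$ and the complex $Q$ are familiar from the work of Hogancamp \cite{Hog} and Elias--Hogancamp \cite{EH}.

\subsection{The functor $V$}
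Consider a disk with $2r$ alternately oriented boundary points, grouped into $r$ consecutive pairs which we call \emph{ends}. Let $\K$ be the homotopy category of complexes with this boundary. Attaching $\tau$ at the $i$-th end gives an autoequivalence $\tau_i$ of $\K$. The morphisms above give natural transformations $\phi_i,\psi_i,\chi_i$, and operations at different ends commute.

Let $o$ be the crossingless tangle which joins the two points of each end. Its endomorphism ring is
\[
\Lambda=\F[x_1,\dots,x_r]/(x_1^2,\dots,x_r^2).
\]
Let $\D$ be the bounded derived category of finitely generated graded $\Lambda$-modules. We define an exact functor $V\colon\K\to\D$ by letting $VX$ be the complex of morphisms from $o$ to $X$. In other words, we cap off all the ends and remember the action of a dot on each cap.

By \eqref{Eq:ext}, $V\phi_i$ is an isomorphism, and we use it to identify $V\tau_iX$ with $VX$. Then $V\psi_i$ becomes the natural transformation $u_i\colon M\to M[2]$ of $\D$ obtained by tensoring with the extension \eqref{Eq:ext} in the $i$-th variable. These are the usual cohomology operators of a complete intersection \cite{Eis}.

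The next lemma says that every morphism in $\D$ is realized after enough twisting. For its second part, suppose the ends are divided into a top row and a bottom row. A crossingless tangle is \emph{split} if none of its arcs joins the two rows, and a complex is split if all its terms are. Put $\boldsymbol\tau=\tau_1\cdots\tau_r$.

\begin{lem}\label{Lem:loc}
For $X,X'\in\K$ and all large $N$, the map
\[
V\colon\Hom^0(\boldsymbol\tau^NX,X')\to\Hom^0_\D(VX,VX')
\]
is bijective. If $X$ is split, the bound on $N$ depends only on $X$ and on a common lower bound for the homological degrees of the groups $\Hom^*(y,X')$, where $y$ runs over the split crossingless tangles.
\end{lem}

\noindent The proof is in section 7.

For a partition $\pi$ of the ends, let $M_\pi$ be the quotient of $\Lambda$ by the relations $x_i=x_j$, for $i$ and $j$ in the same block. If $y$ is a crossingless tangle without circles, then $Vy=M_\pi$, where the blocks correspond to the circles of $\overline o\cup y$.

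A \emph{band tangle} is the blackboard double of a tangle diagram with $r$ endpoints and no closed components, oriented as the boundary of its bands. Capping off a band tangle $T$ gives an unlink, and a path along the edge of a band meets an even number of crossings. Hence $VT\cong M_\pi$, where $\pi$ pairs the two ends of each band. We normalize the internal grading of $T$ so that this module is generated in degree $0$. Note that $\tau_i^{\pm1}T$ is equivalent to a band tangle with one more kink.

\subsection{Koszul duality}
The algebra $\Lambda$ is Koszul, and its dual is
\[
E=\Ext_\Lambda(\F,\F)=\F\langle\xi_1,\dots,\xi_r\rangle/(\xi_i\xi_j+\xi_j\xi_i,\ i\ne j).
\]
By \cite[Theorem 2.12.6]{BGS}, $\D$ is equivalent to the bounded derived category of finitely generated graded $E$-modules. The equivalence takes $\F$ to $E$, and it takes morphisms of weight $w$ to morphisms of cohomological degree $w$.

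Tensoring \eqref{Eq:ext} with $\F$ shows that $u_i$ acts on $\F$ as $\xi_i^2$, up to a sign which we absorb into $\psi$. Likewise, \eqref{Eq:tauj} shows that for $c=2$ the natural transformation $V\chi_i$ acts on $\F$ as $\xi_i$. These elements are central in $E$. By naturality, the transformations act on every quotient module of $E$ by multiplication. We write $u_i=\xi_i^2$ accordingly.

For a set $B$ of ends, put $\xi_B=\sum_{i\in B}\xi_i$. The module $M_\pi$ is an external tensor product of copies of $A$, one for each block $B$, and the copy belonging to $B$ is an extension of $\F$ by $\F$ with class $\xi_B$. Since $\xi_B$ is not a zero divisor, $M_\pi$ corresponds to the module
\[
\widehat M_\pi=E\Big/\sum_B E\xi_B,
\]
up to a shift which depends only on the number of blocks. Now $\xi_B^2=\sum_{i\in B}u_i$, so we obtain the basic relation
\begin{equation}\label{Eq:rel}
\sum_{i\in B}u_i=0\quad\text{on }M_\pi,\qquad\text{for every block $B$ of $\pi$.}
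\end{equation}
For a block $\{i,j\}$, the corresponding factor of $\widehat M_\pi$ has basis $1,\xi_i,\xi_i^2,\dots$.

\begin{lem}\label{Lem:ext}
Let $\pi,\pi'$ be pairings of $r=2m$ ends whose union is a single cycle. Then $\Ext_\Lambda(M_\pi,M_{\pi'})$ vanishes in weights less than $m-1$. Its part of weight $m-1$ is free of rank one over $\F[u_1]$ if $c\ne2$, and over $\F[\xi_1]$ if $c=2$. It is generated by a class $\gamma$ of homological degree $0$.
\end{lem}

\begin{proof}
For $m=1$, the periodic resolution obtained by splicing copies of \eqref{Eq:ext} gives the complex
\[
A\xrightarrow{0}A\xrightarrow{2x}A\xrightarrow{0}A\xrightarrow{2x}\cdots.
\]
Each term is generated in weight zero, and $u_1$ acts by the periodicity. The claim follows.

For $m>1$, take a pair $\{i,j\}$ of $\pi$ not containing $1$. Its elements lie in different pairs of $\pi'$, so $M_{\pi'}$ is free, and hence injective, over $\F[x_i,x_j]/(x_i^2,x_j^2)$. Taking derived homomorphisms in these two variables first replaces $M_{\pi'}$ by the kernel of $x_i-x_j$. This kernel is generated by $x_i+x_j$, in internal degree one. As a module over the other variables, it belongs to the pairing in which the partners of $i$ and $j$ have been joined. Now use induction.
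\end{proof}

\subsection{Recovering $\theta$}
Cutting across the annulus bounded by $L(K,f)$ is a saddle move. It induces a map
\[
\cut\colon Kh^0(L(K,f))\to Kh(U)=A.
\]
Say that $f$ is \emph{admissible} for $K$ if $1$ is in the image of this map.

\begin{prop}\label{Prop:crit}
Let $R$ and $T$ be band tangles such that $\overline R\cup T$ is the double of a diagram of a knot $K$ with writhe $f$. Then $f$ is admissible for $K$ if and only if there is $z\in\Hom^0(R,T)$ with $Vz=\gamma$.
\end{prop}

\begin{proof}
Cut each of the $m$ bands of $R$ near one of its ends. The resulting tangle is isotopic to $o$, so the saddles which repair the cuts define a morphism $\nu\colon o\to R$. After applying $V$, each saddle is a multiplication map. Hence $\nu$ generates the homology of $VR$.

For $z\in\Hom^0(R,T)=Kh^0(L(K,f))$, the module map $Vz$ is therefore determined by $z\nu$. This is the result of cutting the annulus in $m$ places. The first cut turns the annulus into a disk, and the others divide this disk, so $z\nu=\pm\Delta^{m-1}(\cut z)$. The iterated coproduct $\Delta^{m-1}$ is injective and has internal degree $m-1$. So $Vz$ is nonzero of weight $m-1$ exactly when $\cut z$ is a nonzero scalar.
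\end{proof}

Composing with $\phi_1$ shows that if $f$ is admissible, so is $f-1$. Let $\kappa(K)$ be the supremum of the admissible framings.

\begin{prop}\label{Prop:kappa}
$\kappa(U)=0$, and $|\kappa(K)-\theta(K)|\le1$ for every $K$.
\end{prop}

\begin{proof}
The identity of $I$ shows that $0$ is admissible for $U$. The link $L(U,1)$ is the negative Hopf link, which has no homology in $q$-grading $2$, so $1$ is not admissible.

By Lemma~\ref{Lem:Wh}, there is a local map $I\to C(K,\theta(K)-1)$ over $\B$. Its specialization to the ordinary theory is taken by $V$ to an isomorphism. Thus $\kappa(K)\ge\theta(K)-1$.

Suppose $f$ is admissible for $K$ and $f'$ for $-K$. Proposition~\ref{Prop:crit} gives maps
\[
I\to C(K,f)\to C(U,f+f')
\]
which $V$ takes to isomorphisms. So $f+f'\le\kappa(U)=0$. It follows that
\[
\kappa(K)\le-\kappa(-K)\le-\theta(-K)+1=\theta(K)+1.\qedhere
\]
\end{proof}

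Finally, homological degree can be traded for framing. This too is proved in section 7.

\begin{lem}\label{Lem:div}
In the setting of Proposition~\ref{Prop:crit}, suppose that $n\ge0$ and that $z\in\Hom^{2n}(R,T)$ satisfies $Vz=u_1^n\gamma$. Then $\kappa(K)\ge f+n$.
\end{lem}

\section{Cobordisms of Genus One}

\subsection{The two ends of a band}
For distinct ends $i,j$, define natural transformations of weight zero
\begin{align*}
w_{ij}&=\psi_i\phi_j+\phi_i\psi_j &&(c\ne2),\\
w_{ij}&=\chi_i\psi_j^2+\psi_i^2\chi_j &&(c=2).
\end{align*}
Put $(\rho,d)=(1,2)$ in the first case and $(\rho,d)=(2,5)$ in the second. Then $w_{ij}$ is a map $G_{ij}X\to X$, where $G_{ij}=\tau_i^\rho\tau_j^\rho[-d]$. We shift the internal grading of $G_{ij}$ so that $w_{ij}$ preserves both degrees. The functor $V$ takes $w_{ij}$ to
\[
\omega_{ij}=u_i+u_j\quad(c\ne2),\qquad \omega_{ij}=\xi_i\xi_j(\xi_i^3+\xi_j^3)\quad(c=2).
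\]
This element acts by zero on $M_\pi$ if $\{i,j\}$ is a block of $\pi$. In section 7 we show that the relation holds before $V$ is applied.

\begin{lem}\label{Lem:slide}
If $i$ and $j$ are the two ends of a band of a band tangle $T$, then $w_{ij}\colon G_{ij}T\to T$ is null-homotopic.
\end{lem}

\subsection{The hexagon move}
Take $r=6$. Let $R_0$ and $R_1$ be the crossingless band tangles with pairings $(12)(34)(56)$ and $(23)(45)(61)$. We say that knots $K_0$ and $K_1$ differ by a \emph{hexagon move} if they have diagrams whose doubles are $\overline R_0\cup T$ and $\overline R_1\cup T$, for some band tangle $T$ with pairing $(14)(25)(36)$. In both diagrams the strands underlying $T$ can be oriented from odd ends to even ends, so the two diagrams have the same writhe.

\begin{prop}\label{Prop:hex}
If $K_0$ and $K_1$ differ by a hexagon move, then $|\kappa(K_0)-\kappa(K_1)|$ is at most $3$ for $c\ne2$, and at most $4$ for $c=2$.
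\end{prop}

\begin{proof}
Add kinks to $T$ until the writhe is $f=\kappa(K_0)$. The link $\overline R_1\cup R_0$ is $L(U,0)$, so Proposition~\ref{Prop:crit} gives morphisms
\[
R_1\xrightarrow{\ \sigma\ }R_0\xrightarrow{\ z\ }T,
\]
each of which is taken by $V$ to the generator $\gamma$ of weight $2$. Their composite has weight $4$. We will obtain a morphism of weight $2$ by replacing $R_0$ with an iterated cone.

Write $G,w,\omega$ for $G_{14},w_{14},\omega_{14}$, and $G',w',\omega'$ for $G_{36},w_{36},\omega_{36}$. Define $P_1$ and $P_2$ by exact triangles
\[
GR_0\xrightarrow{w}R_0\to P_1\xrightarrow{\partial}GR_0[1],\qquad
G'P_1\xrightarrow{w'}P_1\to P_2\xrightarrow{\partial'}G'P_1[1].
\]

\smallskip\noindent\emph{Extending $z$.}
By Lemma~\ref{Lem:slide}, $w$ and $w'$ vanish on $T$. By naturality, any morphism to $T$ is killed by precomposition with $w$ or $w'$. Thus $z$ extends over $P_1$, and then to a morphism $\tilde z\colon P_2\to T$ of weight $2$.

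\smallskip\noindent\emph{Lifting $\sigma$.}
Let $X$ be obtained from $R_1$ by attaching $j\ge1$ twists $\tau$ at its ends. Both $\Hom^*(X,R_0)$ and $\Hom^*(\tau^j,I)$ are the homology of $L(U,-j)$. A class whose image under $\cut$ is $1$ has weight $2$ in the first group and weight $0$ in the second. Lemma~\ref{Lem:wt} therefore gives:
\begin{itemize}
\item[($*$)] $\Hom^n(X,R_0)$ vanishes in weights less than $2$, and has dimension at most one in weight $2$.
\end{itemize}
The two summands of $\sigma w$ lie in one of these spaces of weight $2$. By Lemma~\ref{Lem:ext}, $V$ is nonzero on each summand, so it is injective on that space. Going around the hexagon and using \eqref{Eq:rel}, we find that $u_4\gamma=-u_1\gamma$. For $c=2$ we find similarly that $\xi_4\gamma=\xi_1\gamma$. Thus $V(\sigma w)=\omega\gamma=0$, and so $\sigma w=0$. In the same way, $\sigma w'=0$.

Since $w\circ G\sigma=\sigma w=0$, there is $g_1\colon GR_1[1]\to P_1$ with $\partial g_1=G\sigma[1]$. Next consider
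\[
\epsilon=w'\circ G'g_1=g_1w'\colon G'GR_1[1]\to P_1.
\]
We have $\partial\epsilon=\pm G(\sigma w')[1]=0$, so $\epsilon$ factors through a morphism $G'GR_1[1]\to R_0$ of internal degree $2$. As an element of $\Hom^{-1}(G'GR_1,R_0)$, this morphism has weight $1$. It vanishes by ($*$), and hence $\epsilon=0$. We obtain
\[
g\in\Hom^{-2}(G'GR_1,P_2),\qquad G'\partial\circ\partial'\circ g=\pm G'G\sigma,
\]
where we have suppressed shifts. The weight of $g$ is $0$.

\smallskip\noindent\emph{The composite is nonzero.}
We claim that $V(\tilde zg)\ne0$. Let $E_0$ be the central subring $\F[u_1,\dots,u_6]$ of $E$ if $c\ne2$, and let $E_0=E$ if $c=2$. Let $\p\subset E_0$ be the prime ideal generated by the elements $u_i+u_{i+1}$, or by the elements $\xi_i+\xi_{i+1}$, respectively. Apply $V$, apply Koszul duality, forget the grading on $E$, and localize at $\p$. We indicate the result by a hat.

The objects $\widehat R_0$, $\widehat R_1$ and $\widehat T$ are modules, after a common shift. Each pair in our three pairings consists of an odd and an even end. So Lemma~\ref{Lem:ext} shows that $V\sigma$ and $Vz$ both have annihilator $\p$ in $E_0$. It follows that $\hat\sigma$ and $\hat z$ are nonzero, and therefore so are $\hat g$ and $\hat{\tilde z}$.

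For $\ell=0,1$, we now check that $\omega,\omega'$ is a regular sequence on $\widehat R_\ell$ with simple quotient. Suppose first that $c\ne2$. Before localization, the module is free of rank $8$ over $\F[u_1,u_3,u_5]$. The elements $\omega,\omega'$ act as $u_1-u_3,\ u_3-u_5$ for $\ell=0$, and as $u_1-u_5,\ u_3-u_1$ for $\ell=1$. So the sequence is regular, and the localized quotient has dimension $8$ over the residue field $\F(u_1)$. It is a module over $E_\p/\p E_\p$, which is the Clifford algebra of a nondegenerate form of rank $6$. This algebra is central simple of dimension $64$, so a module of dimension $8$ is simple.

If $c=2$, the module before localization is $\F[\xi_1,\xi_3,\xi_5]$. The element $\omega_{ij}$ is the product of $\xi_i+\xi_j$ with $\xi_i\xi_j(\xi_i^2+\xi_i\xi_j+\xi_j^2)$, and the second factor is a unit at $\p$. Again the sequence is regular, and the quotient is the residue field.

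Thus $\widehat P_2$ is the simple module $\widehat R_0/(\omega,\omega')$. Since $g$ has weight zero, $\hat g$ is a nonzero module map $\widehat R_1\to\widehat P_2$. It must identify $\widehat P_2$ with the simple module $\widehat R_1/(\omega,\omega')$.

By Lemma~\ref{Lem:ext}, $\Ext^n(\widehat R_1,\widehat T)=0$ for $n<2$. The long exact sequence for $\omega$ gives $\Ext^1(\widehat R_1/\omega,\widehat T)=0$. The long exact sequences for $\omega'$ and $\omega$ then show that both maps
\[
\Ext^2(\widehat R_1/(\omega,\omega'),\widehat T)\to\Ext^2(\widehat R_1/\omega,\widehat T)\to\Ext^2(\widehat R_1,\widehat T)
\]
are injective. Their composite is precomposition with $\hat g$, and $\hat{\tilde z}$ is a nonzero element of the first group. This proves the claim.

\smallskip\noindent\emph{Counting twists.}
The morphism $\tilde zg$ belongs to $\Hom^{2d-2}((\tau_1\tau_3\tau_4\tau_6)^\rho R_1,T)$ and has weight $2$. By Lemma~\ref{Lem:ext}, $V(\tilde zg)$ is a nonzero multiple of $u_1^{d-1}\gamma$. The associated diagram of $K_1$ has writhe $f-4\rho$, so Lemma~\ref{Lem:div} gives
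\[
\kappa(K_1)\ge\kappa(K_0)-4\rho+d-1.
\]
The loss is $3$ for $(\rho,d)=(1,2)$ and $4$ for $(\rho,d)=(2,5)$. Rotating the labels of the ends exchanges $K_0$ and $K_1$, which gives the opposite inequality.
\end{proof}

\subsection{The genus bound}

\begin{proof}[Proof of Theorem~\ref{T1}]
The inequality for $s_c$ is the known one, so we need only consider $\theta$. Let $\lambda=3$ if $c\ne2$, and $\lambda=4$ if $c=2$.

Take a connected cobordism of genus $g=g_*(K)$ from $K$ to $U$. After an isotopy, it consists of births, followed by disjoint oriented band moves, followed by deaths \cite{KSS}. Choose a minimal set of bands which joins the newborn circles to $K$, and perform these moves first. This gives a concordance from $K$ to a knot $K'$. Doing the same from the other end with the remaining bands gives a slice knot $K''$, which is obtained from $K'$ by $2g$ disjoint band moves.

Any one of these bands splits $K'$ into two components, and some other band must rejoin them. Repeating this, we divide the bands into $g$ pairs, each of which takes a knot to a knot. The feet of the two bands in a pair alternate along the knot. Take the union of the two bands with an arc of the knot joining two adjacent feet. A regular neighborhood of this union is a ball which meets the knot in three arcs, and in this ball the two band moves exchange the pairings $(12)(34)(56)$ and $(23)(45)(61)$ of a planar hexagon. The outside strands join odd points to even points, and both closures are connected. So their pairing is $(14)(25)(36)$, and we have a hexagon move.

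Propositions~\ref{Prop:hex} and~\ref{Prop:kappa} now give
\[
|\theta(K)|=|\theta(K')-\theta(K'')|\le\lambda g_*(K)+2.
\]
Apply this to the sum of $N$ copies of $K$, divide by $N$, and let $N\to\infty$.
\end{proof}

\section{Torus Knots and Comparison with the Invariants $s_c$}

\subsection{Torus knots}
Fix $n$, and take $n$ ends on the top and $n$ on the bottom. Let $R$ be the double of the trivial $n$-braid. Let $T_k$ be the double of the braid $(\sigma_1\cdots\sigma_{n-1})^{kn+1}$, with $k$ positive kinks added to each strand. Then $\overline R\cup T_k$ is the double of a diagram of $T_{n,kn+1}$ with writhe
\[
f_k=kn^2+n-1.
\]
Moreover $T_k\simeq T_0\otimes\FT^k$, where $\FT$ is the full twist on all $2n$ strands.

Let $u^+$ and $u^-$ be the sums of the $u_i$ over the top and bottom ends. Relation \eqref{Eq:rel} has two consequences. First, $u^+$ vanishes on $Vy$ for every split crossingless tangle $y$. So it is nilpotent on $VY$ for every split complex $Y$. Second, the knot passes alternately through top and bottom ends, so
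\begin{equation}\label{Eq:n}
u^+=nu_1\quad\text{on }\Ext_\Lambda(VR,VT_k).
\end{equation}
This is where the characteristic enters.

The first consequence has a converse. Its algebraic part is a special case of the classification of thick subcategories of $\D$ (see \cite{CI}), but a direct argument is short.

\begin{lem}\label{Lem:thick}
If $u^+$ and $u^-$ are nilpotent on $M\in\D$, then $M$ is a direct summand of $VY$ for some split complex $Y$.
\end{lem}

\begin{proof}
Write $\boxtimes$ for the external product of modules over the top and bottom variables, and let all variables act on $A$ as $x$. Let $\mathcal T_1$ and $\mathcal T_2$ be the thick subcategories generated by the shifts of $A\boxtimes\F$ and of $A\boxtimes A$, respectively.

On $\F$, the operator $u^+$ is the square of $\xi_{\rm top}$, whose cone is a shift of $A\boxtimes\F$. So in $\D/\mathcal T_1$ it is invertible on $\F$, and hence on every object. Since it is nilpotent on $M$, we have $M\in\mathcal T_1$. In the same way, in $\D/\mathcal T_2$ the operator $u^-$ is invertible on $A\boxtimes\F$, and hence on every object of $\mathcal T_1$. Thus $M\in\mathcal T_2$.

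Now $A\boxtimes A=Vy$, where $y$ has arcs $(2,3),(4,5),\dots,(2n-2,2n-1),(1,2n)$ in each row. By Lemma~\ref{Lem:loc}, the objects isomorphic to $VY$ with $Y$ split are closed under cones. Their summands therefore form a thick subcategory, which contains $\mathcal T_2$.
\end{proof}

We also need a weak form of the stabilization of full twists, due to Rozansky \cite{Roz}; see also \cite{Wil}. A proof is included in section 7.

\begin{lem}\label{Lem:FT}
There is a constant $C$, depending only on $n$, such that $T_k$ is homotopy equivalent to a complex whose terms in degrees greater than $C-2k$ are split.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{T3}]
By Proposition~\ref{Prop:kappa}, it is enough to prove the estimates for $\kappa$.

Suppose $n\ne0$ in $\F$. Let $j\ge0$ satisfy $2j<2k-C$, and use the model for $T_k$ given by Lemma~\ref{Lem:FT}. The complex $\tau_1^jR$ lies in degrees at least $-2j$, so any $z\in\Hom^0(\tau_1^jR,T_k)$ factors through a split subcomplex of $T_k$. Hence $Vz$ is killed by a power of $u^+$. By \eqref{Eq:n} and Lemma~\ref{Lem:ext}, this is not true of $\gamma$. So $f_k-j$ is not admissible. Taking $j$ as large as possible gives the upper bound when $2k>C$. The remaining values of $k$ are covered, uniformly in $c$, by Theorem~\ref{T1}.

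Now suppose $n=0$ in $\F$. Let $M$ be the cone of $u^+\colon VR[-2]\to VR$. Then $u^+$ is nilpotent on $M$. So is $u^++u^-$, because it vanishes on $VR$. Thus $M$ is a summand of $VY$ for a split complex $Y$, which does not depend on $k$. By \eqref{Eq:n} we have $\gamma u^+=0$, so $\gamma$ factors through $M$. It therefore factors as
\[
VR\xrightarrow{\gamma_1}VY\xrightarrow{\gamma_2}VT_k,
\]
where $\gamma_1$ does not depend on $k$.

If $y$ is a split crossingless tangle, the full twists in $\overline y\cup T_k$ can be undone by rotating one half of $\overline y$. So $\Hom^*(y,T_k)$ is independent of $k$, with its homological grading. By the second part of Lemma~\ref{Lem:loc}, $\gamma_2$ lifts to a morphism $\boldsymbol\tau^NY\to T_k$, with $N$ independent of $k$. By the first part, $\gamma_1$ lifts to a morphism $\boldsymbol\tau^{N'}R\to\boldsymbol\tau^NY$, with $N'$ also independent of $k$. The composite shows that $f_k-2nN'$ is admissible for all $k$. Since only finitely many primes divide $n$, one constant serves for all of them.
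\end{proof}

\subsection{Independence of the Rasmussen invariants}
Theorems~\ref{T2} and~\ref{Thm:LN} imply that $\theta_c(K)\ge TB(K)$. The standard Legendrian representative of a positive torus knot $T_{a,b}$ has Thurston--Bennequin number $ab-a-b$. So in every characteristic
\begin{equation}\label{Eq:TB}
\theta_c(T_{n,kn+1})\ge kn(n-1)-1.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T4}]
Put $m=p^2+1$, and let
\[
J_k=T_{p,\,(km^2)p+1}\ \#\ -T_{m,\,(kp^2)m+1}.
\]
Since $p$ does not divide $m$, Theorem~\ref{T3} gives
\[
\theta_p(J_k)\ge km^2p^2-kp^2(m^2-1)-C_p-C_m=kp^2-C_p-C_m.
\]
For $c\ne p$, we apply Theorem~\ref{T3} to the first summand and \eqref{Eq:TB} to the second:
\[
\theta_c(J_k)\le km^2(m-2)-km(m-1)^2+C_p+1=-km+C_p+1.
\]
For large $k$, then, $\theta_p(J_k)>0$, while $\theta_c(J_k)<0$ for all $c\ne p$ at once. By Theorem~\ref{T2}, we may take $K_p=W(J_k,0)$.
\end{proof}

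\begin{proof}[Proof of Corollary~\ref{C1}]
The reduced complex of a knot is defined over $\Z[H]$, and only finitely many denominators are needed to put it in normal form over $\Q[H]$. So $s_p(K)=s_0(K)$ for all but finitely many $p$.

Conversely, $W(T_{2,3},0)$ has $s_c=2$ for all $c$, by Theorem~\ref{Thm:LN}. Sums of this knot, the knots $K_p$, and their inverses realize all the sequences in the statement. This implies linear independence. These sums have Alexander polynomial one, so they are topologically slice \cite{FQ}.
\end{proof}

\subsection{The strength of the bound}
Theorem~\ref{T3} gives $\theta_2(T_{2,2k+1})\ge4k-C_2$ and $\theta_3(T_{3,3k+1})\ge9k-C_3$. These knots have genus $k$ and $3k$, so the constants in Theorem~\ref{T1} are optimal for $c=2$ and $c=3$.

For $c=0$, we use the computation $s_0(W(T_{2,5},5))=2$ of Hedden and Ording \cite{HO}. It implies that $\theta_0(T_{2,5})\ge5$. The knots $T_{2,3}$ and $T_{2,5}\#-T_{2,3}$ both have slice genus one, and their values of $\theta_0$ add up to at least $5$. So one of them has $\theta_0=3g_*=3$.

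Finally, consider the knots
\[
X_k=\big(\#^{5k}\,T_{2,5}\big)\ \#\ -T_{5,5k+1}.
\]
Each of the two summands has genus $10k$. So $X_k$ is in the kernel of every concordance homomorphism which is proportional to the genus on positive torus knots. This includes all the $s_c$ and all other slice-torus invariants. On the other hand,
\[
\theta_0(X_k)\ge25k-(24k+C_5)=k-C_5.
\]
Thus the second term in Theorem~\ref{T1} tends to infinity on this family, while the first is zero.

\section{Lemmas on Twists}

It remains to prove the four lemmas postponed from sections 4, 5 and 6.

\begin{proof}[Proof of Lemma~\ref{Lem:loc}]
Suppose $X$ lies in degrees at most $h$, and use the model \eqref{Eq:tauj} at each end. A term of $\boldsymbol\tau^NX$ of degree greater than $h-2N$ has a copy of $e$ at every end, so it is a sum of shifts of $o$. These terms form a subcomplex $X_N$. Since $VX_N$ is a complex of free modules, the definition of $V$ shows that
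\[
\Hom^0(X_N,X')\to\Hom^0_\D(VX_N,VX')
\]
is bijective.

Choose $h'$ so that $\Hom^n(y,X')=0$ for all $n<-h'$ and all crossingless tangles $y$. In particular, $VX'$ has no homology below degree $-h'$. The quotient $\boldsymbol\tau^NX/X_N$ lies in degrees at most $h-2N$. If $2N>h+h'+1$, it has no morphisms of degree $0$ or $1$ to $X'$, either before or after applying $V$. Restriction to $X_N$ is then bijective on both sides, which proves the first statement.

If $X$ is split, so is $\boldsymbol\tau^NX$. The tangle $o$ is also split. So in this case the condition on $h'$ is needed only for split $y$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lem:div}]
Put $X=\tau_1^{-n}R$. By Proposition~\ref{Prop:crit}, we must find a morphism $X\to T$ which $V$ takes to $\gamma$. Let $\Phi\colon\boldsymbol\tau^NX\to X$ be the composite of the maps $\phi_i$, and complete it to an exact triangle
\[
Y\xrightarrow{\delta}\boldsymbol\tau^NX\xrightarrow{\Phi}X\to Y[1].
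\]
For large $N$, Lemma~\ref{Lem:loc} gives $y\colon\boldsymbol\tau^NX\to T$ with $Vy=\gamma$. The morphisms $y\psi_1^n$ and $z\circ\tau_1^n\Phi$ from $\tau_1^n\boldsymbol\tau^NX$ to $T[2n]$ are both taken by $V$ to $u_1^n\gamma$. By the same lemma, they are equal if $N$ is large. Naturality of $\psi_1$ now gives
\[
y\delta\psi_1^n=y\psi_1^n\circ\tau_1^n\delta=z\circ\tau_1^n(\Phi\delta)=0.
\]

We claim that precomposition with $\psi_1^n$ is injective on $\Hom^*(Y,T)$. The complex $Y$ is an iterated extension of band tangles with one copy of $Q$ inserted. So the cone of $\psi_1^n$ on $Y$ is an iterated extension of band tangles with one copy of $Q$ and one copy of $e$ inserted. Pairing such a piece with $T$ gives the double of a knot diagram, cut open at $e$, with the dual of $Q$ inserted elsewhere. Since a knot has only one component, we can retract a cut end along the band, by Reidemeister moves, until it caps off the dual of $Q$. The resulting complex is contractible, which proves the claim.

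Thus $y\delta=0$, and $y$ factors through $\Phi$. This gives the required morphism.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lem:slide}]
Let $\beta$ be the three-strand braid in which a band passes over or under a single strand. Reidemeister moves give an equivalence
\[
h\colon(\tau^\rho\sqcup1)\otimes\beta\to\beta\otimes(1\sqcup\tau^\rho).
\]
Let $\alpha\colon\tau^\rho\to I$ be a nonzero morphism of weight zero. We can apply $\alpha$ directly, or apply it after $h$. The results are nonzero elements of the same bidegree in
\[
\Hom^*((\tau^\rho\sqcup1)\otimes\beta,\beta)\cong\Hom^*(\tau^\rho,I)\otimes A,
\]
where we have used that $\beta$ is invertible. By Lemma~\ref{Lem:wt}, they are proportional. So morphisms of weight zero slide through crossings, up to scalars.

Now slide the twist $\tau_j^\rho$ along the band until it reaches $\tau_i^\rho$. This gives an equivalence $h\colon\tau_i^\rho\tau_j^\rho T\to\tau_i^{2\rho}T$. Under it, each summand of $w_{ij}$ becomes an element of weight zero in $\Hom^d(\tau^{2\rho},I)$, applied at the end $i$. Let $\mu$ be the element $\psi\otimes\phi$ of this group if $c\ne2$, and $\chi\otimes\psi^2$ if $c=2$. Then $V\mu_i$ is $u_i$ or $\xi_i^5$, so it is nonzero on $VT$. By Lemma~\ref{Lem:wt}, $w_{ij}=\lambda\mu_ih$ for some scalar $\lambda$. But $Vw_{ij}=\omega_{ij}$ vanishes on $VT$, so $\lambda=0$.
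\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lem:FT}]
Let $y$ be a crossingless tangle in which $2j$ arcs join the two rows. We show that $y\otimes\FT^k$ is equivalent to a complex whose non-split terms have degree at most $j(2n^2+2)-2k$. Applying this to the finitely many terms of $T_0$ proves the lemma.

The assertion is clear if $j=0$ or $k=0$, and we argue by induction on $k$. An isotopy replaces one factor $\FT$ by a full twist on the $2j$ through strands of $y$. These strands are alternately oriented, so this twist has $2j^2$ negative crossings and fewer than $2n^2$ positive ones. In its cube of resolutions, the identity braid occurs once, in degree $-2j^2$. Every other resolution has fewer through strands and degree at most $2n^2$.

Thus $y\otimes\FT^k$ is an iterated extension of complexes of two kinds. The first is $y\otimes\FT^{k-1}$, lowered in degree by $2j^2\ge2$. The others are of the form $y'\otimes\FT^{k-1}$, raised in degree by at most $2n^2$, where $y'$ has at most $2j-2$ through strands. By induction, each of these is equivalent to a complex which satisfies the required bound. The same is then true of their extension.
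\end{proof}

\end{document}
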